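\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\x}{\mathbf x}
\newcommand{\tO}{\widetilde O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\title{Multiplicity two and unstable Allen-Cahn minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a two-sided non-degenerate minimal hypersurface of a closed manifold of dimension $n\ge3$ is an Allen-Cahn limit interface with multiplicity greater than one if and only if it is unstable. The solutions come from a doubling construction which works for every Morse index and needs no symmetry or genericity. For degenerate stable hypersurfaces, we prove multiplicity one at quartic minima of the area and show that it can fail at sextic ones.
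\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a closed Riemannian manifold and $W(u)=(1-u^2)^2/4$. Beginning with Modica-Mortola (\cite{MM}), minimal hypersurfaces of $M$ have been studied through the Allen-Cahn equation
\begin{equation}\label{AC}
\e^2\Delta u-W'(u)=0,
\end{equation}
which is the Euler-Lagrange equation of
\[
E_\e(u)=\int_M\e\frac{|\nabla u|^2}{2}+\frac{W(u)}{\e}.
\]
Throughout, $\Gamma\subset M$ is a smooth, closed, connected, embedded minimal hypersurface, and $\sigma_0=\int_{-1}^1\sqrt{2W}$. Suppose that, along a sequence $\e\to0$, there are solutions $|u_\e|\le1$ in a fixed neighborhood of $\Gamma$ whose nodal sets converge to $\Gamma$ in the Hausdorff distance, and whose energy measures converge to $m\sigma_0$ times the area measure of $\Gamma$, with $m>0$. We then call $\Gamma$ a \emph{limit interface with multiplicity $m$}. By \cite{HT}, $m$ is an integer. Nothing is assumed about the Morse index of $u_\e$.

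Guaraco-Marques-Neves (\cite{GMN}) proved that $m=1$ if $\Gamma$ is two-sided and strictly stable. In the other direction, del Pino-Kowalczyk-Wei-Yang (\cite{DKWY}) obtained $m>1$, along suitable sequences of $\e$, when $\Gamma$ is non-degenerate and $|A|^2+\Ric(\nu,\nu)>0$ at every point. This pointwise condition is much stronger than instability. Our main result closes the gap and turns the theorem of \cite{GMN} into a characterization.

\begin{theorem}\label{A}
Let $n\ge3$ and let $\Gamma$ be two-sided and non-degenerate. Then $\Gamma$ is a limit interface with multiplicity greater than one if and only if it is unstable. In that case there are solutions $u_\e$ on all of $M$, for every small $\e$, which have $\Gamma$ as their limit interface with multiplicity two.
\end{theorem}

The one-sided statement of \cite{GMN} also becomes an equivalence.

\begin{corollary}\label{onesided}
Let $n\ge3$ and let $\Gamma$ be one-sided, with non-degenerate two-sided double cover. Then $\Gamma$ is a limit interface if and only if this cover is unstable.
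\end{corollary}

A metric is \emph{bumpy} if all closed immersed minimal hypersurfaces are non-degenerate. Such metrics are generic (\cite{White}). For them the construction can be iterated.

\begin{corollary}\label{bumpy}
If $n\ge3$ and $g$ is bumpy, every unstable $\Gamma$ is a limit interface with multiplicity $2^k$, for each $k\ge1$.
\end{corollary}

These results rest on a theorem about minimal hypersurfaces.

\begin{theorem}\label{B}
Let $n\ge3$. Suppose that $\Gamma$, or its two-sided double cover if $\Gamma$ is one-sided, is non-degenerate and unstable. For every large $N$ there is a closed, connected, embedded minimal hypersurface $\Sigma_N$ which consists of two sheets over $\Gamma$ joined by $N$ catenoidal necks. It satisfies $|\Sigma_N|<2|\Gamma|$, and $\Sigma_N\to2\Gamma$ as varifolds and in the Hausdorff distance.
\end{theorem}

Two ideas drive the proof. The first is that the height of the sheets should be modeled on a minimizer $w$ of the second variation of area among functions with $|w|\le1$, with the necks filling the contact set $\{w=1\}$. This $w$ is positive whatever the index of $\Gamma$, which gives embeddedness. The second is to solve the minimal surface equation modulo translations of the necks for a whole family of positions, and then maximize the true area over the positions. No non-degeneracy of the configuration is needed, and the maximum persists when area is replaced by $E_\e$.

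We also weaken the hypothesis of \cite{GMN}. If $\Gamma$ is two-sided and stable, a neighborhood of $\Gamma$ has a canonical foliation by constant mean curvature hypersurfaces $\Gamma_s$, with $\Gamma_0=\Gamma$ (see Section \ref{sec:deg}). Strict stability means $|\Gamma_s|\ge|\Gamma|+cs^2$ for some $c>0$ and all small $|s|$.

\begin{theorem}\label{C}
Let $n\ge2$ and let $\Gamma$ be two-sided and stable.
\begin{enumerate}
\item If $|\Gamma_s|\ge|\Gamma|+cs^4$ for some $c>0$ and all small $|s|$, then $\Gamma$ can only have multiplicity one as a limit interface.
\item In every dimension there are examples with $|\Gamma_s|\ge|\Gamma|+cs^6$ in which $\Gamma$ is a limit interface with multiplicity two.
\end{enumerate}
\end{theorem}

A minimum of finite order has even order, so the exponent in (1) is optimal. Part (2) also shows that non-degeneracy cannot be dropped from Theorem \ref{A}. We do not settle the case $n=2$ of Theorem \ref{A}, nor whether all multiplicities occur on a general unstable $\Gamma$.

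\subsection{Multiplicity and Morse index}
For bumpy metrics, solutions of bounded energy and bounded index converge with multiplicity one. This is due to Chodosh-Mantoulidis (\cite{CM}) for $n=3$, to Florit-Simon and Serra (\cite{FS}) for $n=4$, and to Liu-Luo-Wang-Wei-Wei-Wu (\cite{LLW}) for $n\le7$. Theorem \ref{A} shows that, without the index bound, this fails at every unstable hypersurface. Among results with no index bound, we mention the anisotropic version of \cite{GMN} in \cite{CL}, the isoparametric examples in \cite{HP}, and the degenerate hypersurfaces in \cite{CG} which are not limit interfaces at all.

\subsection{Doubling constructions}
Doubling was introduced by Kapouleas (see \cite{KY}). The use of sums of Green's functions to model the sheets is his linearized doubling method (\cite{K}), developed in general three-manifolds by Kapouleas-McGrath (\cite{KM}). Kapouleas-Zou (\cite{KZ}) doubled the equator of $S^4$.

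The work closest to Theorem \ref{B} is that of Chu-Stern (\cite{CS}). They recognized the matching conditions as the critical point equations of a Coulomb-type energy, and doubled two-sided surfaces of index one in generic three-manifolds, along a sequence of values of $N$. They proposed higher index and higher dimension as further problems. Our variational view of the neck positions comes from their paper.

The argument which keeps the necks apart is a local version of Lieb's argument for Coulomb gases (see \cite{RS}). Our passage to the Allen-Cahn equation adapts the method of Pacard-Ritor\'e (\cite{PR,Pacard}). The idea of sliding barriers built on constant mean curvature leaves is from \cite{GMN}.

\section{Organization}

Section \ref{sec:not} fixes notation and Section \ref{sec:models} collects facts on graphs, Green's functions and catenoids. Section \ref{sec:necks} determines the sizes of the necks from their positions. Section \ref{sec:B} proves Theorem \ref{B} from a gluing statement, which is established in Section \ref{sec:glue}. Section \ref{sec:A} proves Theorem \ref{A} and its corollaries. Section \ref{sec:deg} proves Theorem \ref{C}.

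\section{Notation}\label{sec:not}

The letters $C,c$ denote positive constants. The symbol $o(\cdot)$ refers to $N\to\infty$ in Sections \ref{sec:necks}--\ref{sec:glue}, and to $\e\to0$ afterwards. Mean curvature is the divergence of the outward, or upward, unit normal.

\medskip
\begin{tabular}{ll}
$d$ & is $n-1$, and $\omega=|S^{d-1}|$.\\
$V$ & is $|A|^2+\Ric(\nu,\nu)$ on $\Gamma$.\\
$J$, $Q$ & are $\Delta+V$ and $Q(v)=\int_\Gamma|\nabla v|^2-Vv^2$.\\
$\ell$ & is $N^{-1/d}$.\\
$\chi$ & is a smooth cutoff, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.\\
$\Delta_E$ & is the Euclidean Laplacian in normal coordinates.\\
$\Phi$ & is $\frac1{2\pi}\log r$ if $d=2$, and $-\frac{r^{2-d}}{(d-2)\omega}$ if $d\ge3$.\\
$\psi$ & is $\tanh(z/\sqrt2)$, so that $\psi'=(1-\psi^2)/\sqrt2$.\\
$C^{k,\alpha}_\e$ & is the H\"older space of the metric $\e^{-2}g$. We fix $\alpha=1/4$.
\end{tabular}
\medskip

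In Sections \ref{sec:models}--\ref{sec:A} we assume the hypotheses of Theorem \ref{B}. Equivalently: $d\ge2$, the operator $J$ is invertible both on functions on $\Gamma$ and on sections of the normal bundle, and $Q(v)<0$ for some function $v$.

\section{Graphs, Green's functions and catenoids}\label{sec:models}

\subsection{Graphs}
Let $(x,t)$ be Fermi coordinates over $\Gamma$. If $\Gamma$ is one-sided, $t$ is defined locally up to sign, and our constructions do not depend on the sign. We have $d\vol_g=\Theta\,d\vol_\Gamma dt$ with $\Theta=1-\frac12Vt^2+O(t^3)$. A graph $t=f(x)$ with bounded gradient has area element
\begin{equation}\label{areael}
\sqrt{1+|\nabla f|^2}-\tfrac12Vf^2+O(|f||\nabla f|^2+|f|^3),
\end{equation}
and its mean curvature satisfies
\begin{equation}\label{meancurv}
-\Theta H=Jf+\mathcal N(f)+\mathcal Q(f),\qquad \mathcal N(f)=\dv\frac{\nabla f}{\sqrt{1+|\nabla f|^2}}-\Delta f.
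\end{equation}
Here $\mathcal N(f)$ is a sum of terms $\nabla f*\nabla f*\nabla^2f$, and $\mathcal Q(f)$ is a sum of terms $f\nabla^2f$, $\nabla f*\nabla f$, $f\nabla f$ and $f^2$. The coefficients are smooth in $(x,f,\nabla f)$.

\subsection{Green's functions}
Let $G$ be the kernel of $J^{-1}$ on functions, and write $Gf=J^{-1}f$. With $r=\dist(\cdot,y)$, the standard parametrix gives
\begin{equation}\label{green}
\begin{gathered}
G(\cdot,y)=\Phi(r)+R(y)+\mathcal E_y,\\
|\mathcal E_y|\le Cr^{3-d},\qquad|\nabla^k\mathcal E_y|\le C_kr^{1-k}(1+r^{3-d})\quad(k\ge1).
\end{gathered}
\end{equation}
Here $R$ is the Robin function if $d=2$, and $R=0$ if $d\ge3$. The kernel of $J^{-1}$ on normal sections has a singularity of the same order.

\subsection{Catenoids}
The catenoid $\mathcal C_\tau\subset\R^d\times\R$ is $\{|t|=\gamma_\tau(r)\}$, where
\[
\gamma_\tau(r)=\tau\int_1^{r/\tau}(s^{2d-2}-1)^{-1/2}ds.
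\]
Put $q(\tau)=\omega\tau^{d-1}$. Put $a(\tau)=\tau\log(2/\tau)$ if $d=2$, and $a(\tau)=\tau\gamma_1(\infty)$ if $d\ge3$. For $r\ge2\tau$,
\begin{equation}\label{cat}
\gamma_\tau=a(\tau)+q(\tau)\Phi+e_\tau,\qquad
|\nabla^ke_\tau|+\tau|\nabla^k\partial_\tau e_\tau|\le C_k\tau(\tau/r)^{3d-4}r^{-k}.
\end{equation}
Let $\nu_1,\dots,\nu_d$ be the horizontal components of the unit normal of $\mathcal C_1$. They are Jacobi fields of size $O(r^{1-d})$. Let $C^{k,\alpha}_\beta$ be the weighted H\"older space of functions that are $O(r^\beta)$.

\begin{lemma}\label{catlemma}
For $0<\delta<1/2$, the Jacobi operator of $\mathcal C_1$ is Fredholm from $C^{2,\alpha}_{2-d+\delta}$ to $C^{0,\alpha}_{-d+\delta}$. Its range consists of the functions orthogonal to $\nu_1,\dots,\nu_d$.
\end{lemma}

\begin{proof}
The indicial roots at the ends are integers. By \cite{LM}, the operator is Fredholm and its range is the annihilator of the Jacobi fields that are $O(r^{-\delta})$. To find these, separate variables.

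The rotationally symmetric fields are spanned by vertical translation, which is odd, and dilation, which is even. Neither decays, so no combination decays at both ends. In the mode of degree one, the radial factor $r^{1-d}$ of the $\nu_i$ is a positive solution, and every decaying solution is a multiple of it. In a mode of degree $k\ge2$ this factor is a strict supersolution, and decaying solutions are $O(r^{2-d-k})$. They vanish by the maximum principle.
\end{proof}

\section{The sizes of the necks}\label{sec:necks}

\subsection{An obstacle problem}
Let $w\ge0$ minimize $Q$ over $\{|v|\le1\}$, so that $Q(w)<0$. Since $w\ge0$, only the upper constraint is active, and $w$ solves an obstacle problem with bounded right-hand side. By its regularity theory (\cite{KS}), $w\in W^{2,s}$ for all $s<\infty$ and
\[
Jw=\mu:=V\,1_{\{w=1\}}\ge0.
\]
As $\mu=\mu w$, we have $\int\mu=-Q(w)>0$, and $w>0$ by the strong maximum principle. Set $\lambda_*=1/\int\mu$ and $\rho_*=\lambda_*\mu$.

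Given a bounded probability density $\rho$ on $\Gamma$, consider the system
\begin{equation}\label{cont}
\lambda p=G(\rho p^{d-1}),\qquad\int\rho p^d=1,
\end{equation}
for a number $\lambda>0$ and a function $p>0$. When $\rho=\rho_*$, it is solved by $(\lambda_*,w)$.

\begin{lemma}\label{limit}
\begin{enumerate}
\item For $\rho=\rho_*$, the linearization of \eqref{cont} at $(\lambda_*,w)$ is invertible on $\R\times C^{0,1/2}(\Gamma)$.
\item Every solution of \eqref{cont} has $\lambda\le\lambda_*$, with equality only if $\rho=\rho_*$ and $p=w$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the identity $Q(v)+\int v^2Jp/p=\int p^2|\nabla(v/p)|^2$, valid for $p>0$.

(1) The linearization is Fredholm of index zero. An element of its kernel satisfies
\[
\dot\lambda\mu+\lambda_*J\dot p=(d-1)\rho_*\dot p,\qquad\int\rho_*\dot p=0.
\]
Integrating against $w$ gives $\dot\lambda=0$. Then $Q(\dot p)+(d-1)\int\mu\dot p^2=0$, so the identity shows that $\dot p$ is a multiple of $w$. Hence $\dot p=0$.

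(2) By the identity, $w\le1$ and H\"older's inequality,
\[
0\le\int p^2|\nabla(w/p)|^2=-\frac1{\lambda_*}+\frac1\lambda\int\rho p^{d-2}w^2\le-\frac1{\lambda_*}+\frac1\lambda.
\]
If $\lambda=\lambda_*$, then $p$ is a multiple of $w$ and $\rho$ is supported in $\{w=1\}$. Now \eqref{cont} gives $p=w$ and $\rho=\rho_*$.
\end{proof}

\subsection{The matching equations}
A configuration $\x\in\Gamma^N$ is \emph{$s$-separated} if its points are at mutual distance at least $s$. Write $\rho_\x=\frac1N\sum\delta_{x_j}$, and let $\mathsf d$ be the $1$-Wasserstein distance. Fix $\kappa>0$ so small that there are $\kappa\ell$-separated configurations with $\rho_\x\to\rho_*$. This is possible because $\rho_*$ is bounded. One more smallness condition on $\kappa$ will be imposed in Claim \ref{better}. Constants may depend on $\kappa$ unless we say otherwise.

If $\x$ is $\kappa\ell/4$-separated, comparison with an integral gives
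\begin{equation}\label{sums}
\frac1N\sum_{\dist(x,x_j)\le s}(\dist(x,x_j)+\ell)^{-k}\le
\begin{cases}C(s+\ell)^{d-k},&0\le k<d,\\ C\log N,&k=d.\end{cases}
\end{equation}
Let $G_\ell=G-\chi(16r/\kappa\ell)(G-R(y))$. This kernel equals $R$ on the diagonal and $G$ at distance at least $\kappa\ell/8$. Define $T_\x v=\frac1N\sum_jG_\ell(\cdot,x_j)v(x_j)$. The discrete version of \eqref{cont} is
\begin{equation}\label{disc}
\lambda p-\iota\,p\log p=T_\x(p^{d-1}),\qquad\frac1N\sum_jp(x_j)^d=1,
\end{equation}
where $\iota=1/(2\pi N)$ if $d=2$ and $\iota=0$ otherwise. Given a solution, define $\tau$ by $a(\tau)=\lambda Nq(\tau)$. Explicitly,
\begin{equation}\label{tau}
\tau=2e^{-2\pi\lambda N}\quad(d=2),\qquad\tau^{d-2}=\frac{a(1)}{\omega\lambda N}\quad(d\ge3).
\end{equation}
Put $q=q(\tau)$, $\tau_j=\tau p(x_j)$, $q_j=q(\tau_j)$ and $a_j=a(\tau_j)$. Multiplying \eqref{disc} at $x_j$ by $Nq$, we obtain
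\begin{equation}\label{match}
a_j=\sum_{k\ne j}q_kG(x_j,x_k)+q_jR(x_j),\qquad\sum_j\tau_j^d=N\tau^d.
\end{equation}

\begin{lemma}\label{sizes}
There is $\eta>0$ such that, for $N$ large and every $\kappa\ell/4$-separated $\x$ with $\mathsf d(\rho_\x,\rho_*)<2\eta$, the system \eqref{disc} has a unique solution in a fixed small ball about $(\lambda_*,w)$ in $\R\times C^{0,1/2}$. It depends continuously on $\x$ and has the following properties.
\begin{enumerate}
\item If $\rho_\x\to\rho$, a subsequence of the solutions converges to a solution of \eqref{cont}. If $\rho=\rho_*$, the limit is $(\lambda_*,w)$.
\item Moving a single point of $\x$ changes $(\lambda,p)$ by $o(\ell)$.
\item For any numbers $b_j$ there are $\dot\tau_j$, linear in $b$, such that $\max|\dot\tau_j|\le C\max|b_j|$ and
\[
a'(\tau_j)\dot\tau_j-\sum_kG_\ell(x_j,x_k)q'(\tau_k)\dot\tau_k=b_j.
\]
\end{enumerate}
\end{lemma}

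\begin{proof}
By \eqref{green} and \eqref{sums}, $T_\x$ is uniformly bounded from $C^0$ to $C^1$. If $\rho_\x\to\rho$, then $\rho$ is bounded, and $T_\x v\to G(\rho v)$ pointwise for continuous $v$. By Arzel\`a-Ascoli, the convergence holds in the operator norm of $C^{0,1/2}$. So, for $\eta$ small and $N$ large, \eqref{disc} is a $C^1$-small perturbation of \eqref{cont} with $\rho=\rho_*$. Lemma \ref{limit}(1) and the inverse function theorem give the solution, a uniform bound for the inverse of the linearization, and (1).

Moving one point changes \eqref{disc} by at most
\[
CN^{-1}\sup_y\|G_\ell(\cdot,y)\|_{C^{0,1/2}}\le C\ell^{3/2}\log N.
\]
This gives (2).

For (3), we solve the linearization of \eqref{disc} at the points $x_j$ with right-hand side $b_j/Nq$. Let $D=\lambda-\iota(1+\log p)$, and seek the variation of $p(x_j)$ in the form $b_j/(NqD(x_j))+\dot p(x_j)$. It suffices that $(\dot\lambda,\dot p)$ solve the linearized system with a right-hand side which is bounded in $C^1\times\R$ by $C\max|b_j|/Nq$. Hence $\dot\lambda$ and the variations of the $p(x_j)$ obey the same bound. By \eqref{tau}, $\tau+|d\tau/d\lambda|\le CNq$, and (3) follows.
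\end{proof}

\section{Proof of Theorem \ref{B}}\label{sec:B}

Let $\mathcal K_0$ be the compact set of $\kappa\ell$-separated configurations with $\mathsf d(\rho_\x,\rho_*)\le\eta$. Put
\[
\tau_*=\min_{\mathcal K_0}\tau,\qquad\mathcal K=\{\x\in\mathcal K_0:\tau\le2\tau_*\}.
\]
Given $K\ge3$, let $\mathcal A\supset\mathcal K$ be the open set on which the mutual distances exceed $\kappa\ell/4$, $\mathsf d(\rho_\x,\rho_*)<2\eta$, and $K^{-1}<\tau/\tau_*<K$. Finally, let
\[
P_i=\frac1N\sum_{j\ne i}p(x_j)^{d-1}G(\cdot,x_j).
\]
The next statement is proved in Section \ref{sec:glue}.

\begin{proposition}\label{glue}
Fix $\kappa$ and $K$. For $N$ large there is a smooth family of closed, connected, embedded hypersurfaces $\Sigma_\x=\partial\Omega_\x$, $\x\in\mathcal A$, with the properties below. They involve smooth functions $\zeta_j:M\to T_{x_j}\Gamma$, where $\zeta_j$ depends smoothly on $x_j$ and on no other point. Write $\zeta=(\zeta_j)$ and $F(\x)=|\Sigma_\x|$.
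\begin{enumerate}
\item $\Sigma_\x$ consists of two sheets joined by $N$ necks, which converge to the catenoid after rescaling. Uniformly in $\x$, it converges to $2\Gamma$ as a varifold and in the Hausdorff distance.
\item $\int_{\Omega_\x}\zeta=0$, and $H=\mathbf m\cdot\zeta$ on $\Sigma_\x$ for some $\mathbf m=(\mathbf m_j)$. If $\mathcal J$ is the linearization of $H-\mathbf m\cdot\zeta$ under normal variations, then $(\xi,\dot{\mathbf m})\mapsto(\mathcal J\xi-\dot{\mathbf m}\cdot\zeta,\int_{\Sigma_\x}\xi\zeta)$ is invertible.
\item The $d\times d$ matrices $\int_{\Omega_\x}\partial_{x_i}\zeta_i$ are invertible.
\item $2|\Gamma|-F=c_dN\tau^d(1+o(\ell))$, where $c_d>0$ depends only on $d$.
\item $\partial_{x_i}F=2Nq^2\big[p(x_i)^{d-1}\nabla P_i(x_i)+o(\ell)\big]$.
\end{enumerate}
\end{proposition}

Differentiating the constraint in (2) gives $\partial_{x_i}F=-\mathbf m_i\cdot\int_{\Omega_\x}\partial_{x_i}\zeta_i$. By (3), $\Sigma_\x$ is minimal at every critical point of $F$. Theorem \ref{B} therefore follows from the next proposition.

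\begin{proposition}\label{interior}
If $\kappa$ is small, $K$ is large and $N$ is large, every maximum point of $F|_{\mathcal K}$ is interior to $\mathcal K$.
\end{proposition}

\begin{proof}
Consider maximum points $\x$ along a sequence $N\to\infty$. Comparing with a minimizer of $\tau$ and using (4), we find $\tau/\tau_*\to1$. By \eqref{tau}, $\lambda\ge\max_{\mathcal K_0}\lambda-o(1)$. Since $\mathcal K_0$ contains configurations converging to $\rho_*$, we get $\liminf\lambda\ge\lambda_*$. Lemmas \ref{sizes}(1) and \ref{limit}(2) now give
\[
\rho_\x\to\rho_*,\qquad(\lambda,p)\to(\lambda_*,w).
\]
So only the separation constraint can be active. Suppose that $\dist(x_1,x_2)=\varrho:=\kappa\ell$. Write $P=P_1$, $B_j=B_\varrho(x_j)$ and $\Gamma'=\Gamma\setminus\bigcup_{j\ge2}B_j$. Note that $x_1\in\Gamma'$.

\begin{claim}\label{better}
If $\kappa$ is small, there is $y\in\Gamma'$ with $P(y)-P(x_1)\ge\dist(y,x_1)^2+\varrho^2$.
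\end{claim}

In the proof of this claim, $N$ is large and the constants do not depend on $\kappa$. Spread each charge over its ball:
\[
\tilde\rho=\frac1N\sum_{j\ge2}p(x_j)^{d-1}|B_j|^{-1}1_{B_j},\qquad\tilde P=G\tilde\rho.
\]
For fixed $\kappa$, the densities $\tilde\rho$ are bounded and converge weakly to $\rho_*$. Thus $\sup_y\int|G(y,\cdot)|\tilde\rho\le C$ for $N$ large.

If $Jf=0$ in $B_j$, the mean of $f$ on $B_j$ differs from $f(x_j)$ by at most $C\varrho^2$ times the mean of $|f|$. To see this, test the equation with the radial function supported in $\overline{B_j}$ whose Euclidean Laplacian is the uniform probability measure minus $\delta_{x_j}$. Applying this estimate to $f=G(y,\cdot)$, we get
\begin{equation}\label{smear}
|\tilde P-P|\le C\varrho^2\quad\text{on }\Gamma'.
\end{equation}

Let $\mathcal U=\tilde P-\dist(\cdot,x_1)^2$. By Laplacian comparison, in the sense of distributions,
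\[
\Delta\mathcal U\ge c\kappa^{-d}1_{\Gamma\setminus\Gamma'}-C.
\]
For small $\kappa$, $\mathcal U$ is subharmonic on $\Gamma\setminus\Gamma'$, so it attains its maximum over $\Gamma$ at some $y\in\Gamma'$. The ball $B_2$ covers a fixed fraction of $B_{\varrho/2}(x_1)$. Green's formula on $B_\varrho(x_1)$ then gives
\[
\mathcal U(y)\ge\mathcal U(x_1)+\varrho^2(c\kappa^{-d}-C).
\]
Together with \eqref{smear}, this proves the claim.

\begin{claim}
If $K$ is large, replacing $x_1$ by $y$ gives a point of $\mathcal K$ with larger $F$.
\end{claim}

Let $D=\dist(y,x_1)>0$. Take a minimizing geodesic from $x_1$ to $y$ and divert it around the disjoint balls $B_{\varrho/3}(x_j)$, $j\ge2$. This gives a unit speed path $x(s)$ of length at most $CD$. Let $\x(s)$ be the configuration with $x(s)$ in place of $x_1$. It is $\varrho/3$-separated, and $\mathsf d(\rho_{\x(s)},\rho_*)=o(1)$.

We keep $\lambda$, $\tau$ and $P$ for the values at $s=0$. By Lemma \ref{sizes}(2), \eqref{disc} and \eqref{sums}, the quantities $p(x_1)$ and $\nabla P_1(x_1)$ associated with $\x(s)$ are bounded and equal
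\[
P(x(s))/\lambda+o(\ell)\qquad\text{and}\qquad\nabla P(x(s))+o(\ell).
\]
In particular $c\le P(x(s))\le C$. By \eqref{tau}, $\tau^{d-2}$ changes along the path by a factor $1+o(\ell)$. As long as $\x(s)\in\mathcal A$, properties (4) and (5) yield
\[
-\frac{d}{ds}\log(2|\Gamma|-F)=\beta\Big[\frac d{ds}P(x(s))^d+o(\ell)\Big],\qquad
\beta=\frac{2\omega^2\tau^{d-2}}{d\,c_d\lambda^{d-1}}\le C.
\]
So $\log(2|\Gamma|-F)$ varies by at most a constant independent of $K$. By (4) the same holds for $\log\tau$. Hence the whole path lies in $\mathcal A$ if $K$ is large.

By Claim \ref{better}, $P(y)^d-P(x_1)^d\ge c\varrho D$, which dominates the integrated error $o(\ell)D$. Thus $F$ is larger at the endpoint. The endpoint is $\varrho$-separated, and by (4) its value of $\tau$ is at most $(1+o(1))\tau_*$. So it lies in $\mathcal K$. This proves the claim, which contradicts the choice of $\x$.
\end{proof}

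\section{Proof of Proposition \ref{glue}}\label{sec:glue}
\setcounter{claim}{0}

We write $A\lesssim B$, or $A=\tO(B)$, if $|A|\le C_\delta\tau^{-\delta}B$ for every $\delta>0$, uniformly in $N$ and $\x\in\mathcal A$. This absorbs logarithms of $\tau$ and, when $d=2$, powers of $N$. Thus $1\lesssim N\tau^{d-2}\lesssim1$ and $Nq\lesssim\tau$.

We glue at the scale $\sigma=\tau^{1-1/d}$, which satisfies
\begin{equation}\label{scales}
\sigma^d=\tau^{d-1},\qquad(\tau/\sigma)^{d-1}=\sigma,\qquad\sigma^2\le\tau,\qquad\tO(\sigma)=o(\ell).
\end{equation}
Let $r$ be the minimum of $\ell$ and the distance to the nearest $x_j$. Near $x_j$ we use normal coordinates $y$ on $\Gamma$, so that $r=|y|$. Our weight is
\[
\theta=\tau^{d-2}r^{-d}.
\]
Where $r\ge c\tau$, we have $1\lesssim\theta$, $(1+r\theta)^2\lesssim\theta$ and $\tau r\theta\le C$. At $r=\sigma$ we have $\theta=1/\tau$.

\subsection{The approximate solution}
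Let $\phi=\sum q_jG(\cdot,x_j)$. By \eqref{green}, \eqref{sums} and \eqref{match}, near $x_j$ we have
\begin{equation}\label{hj}
\phi=a_j+q_j\Phi+h_j,\qquad|\nabla^kh_j|\lesssim\tau r^{1-k}\quad(k\ge0,\ \tau_j\le r\le4\sigma).
\end{equation}
Put $\tau_0=4K\tau_*$, so that $2\le\tau_0/\tau_j\le C$. Define $f_0=\phi$ for $r\ge2\sigma$. For $\tau_j\le r\le2\sigma$, define
\begin{equation}\label{f0}
f_0=\gamma_{\tau_j}+\big(1-\chi(r/2\tau_0)\big)h_j-\big(1-\chi(r/\sigma)\big)e_{\tau_j}.
\end{equation}

We check that $f_0\ge c\tau$ outside the \emph{cores} $\{r\le2\tau_j\}$. For $r\le2\sigma$ this follows from \eqref{f0}. For $r\ge\sigma$, the function $\phi$ equals $NqT_\x(p^{d-1})=(1+o(1))a(\tau)p$ plus at most one term $q_j(G-G_\ell)(\cdot,x_j)$. That term is at least $-(\frac12+o(1))a_j$.

Hence $S=\{|t|=f_0\}$ is a closed embedded hypersurface. In the coordinates $(y,t)$, it agrees with $\mathcal C_{\tau_j}$ for $r\le2\tau_0$.

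Fix an outward transversal field on $\mathcal C_1$ which has the symmetries of $\mathcal C_1$ and equals $\pm\partial_t$ for $r\ge2$. By scaling, it gives a field $\mathbf n$ on $S$, equal to $\pm\partial_t$ outside the cores. For a function $v$ on $S$, let $S_v$ be obtained by adding $v\mathbf n$ in coordinates. Outside the cores, $S_v$ consists of the graphs $t=\pm(f_0+v^\pm)$. The \emph{even part} $\frac12(v^++v^-)$ is a function on $\Gamma$, and the \emph{odd part} $\frac12(v^+-v^-)$ is a normal section.

Let $\mathcal H(v)=-\Theta H_{S_v}$. Let $L_j$ be the linearization of the Euclidean version of $\mathcal H$ at $\mathcal C_{\tau_j}$. It is the Jacobi operator applied to $\langle\mathbf n,\nu\rangle v$.

Fix a smooth $\chi_0\ge0$, nonzero and supported in $(1,2)$. Define $\zeta_j$ by
\[
\zeta_j\,d\vol_g=\chi_0(|y|/\tau_0)\,y\,dy\,dt
\]
for $|t|$ below a fixed height, and cut it off beyond that height. Near $S$, $\hat\zeta_j=\Theta\zeta_j$ does not depend on $t$. The equations in (2) become
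\begin{equation}\label{proj}
\mathcal H(v)+\mathbf m\cdot\hat\zeta=0,\qquad\int\chi_0(|y|/\tau_0)\,y\,(v^++v^-)\,dy=0\quad\text{near each }x_j.
\end{equation}

Let $|\cdot|_{0,\alpha}$ denote the scale-invariant local H\"older norm at scale $r$, and put
\[
\|f\|_\cY=\sup\theta^{-1}|f|_{0,\alpha},\qquad
\|v\|_\cX=\sup\Big(|v|+\frac{|\nabla v|}{1+r\theta}+\theta^{-1}|\nabla^2v|_{0,\alpha}\Big).
\]
Let $\cX_0\subset\cX$ be the subspace defined by the linear constraints in \eqref{proj}. Outside the cores, $\|f_0\|_\cX\lesssim\tau$, by \eqref{sums} and \eqref{cat}. The pointwise bounds below include the corresponding H\"older bounds.

\subsection{Solving modulo translations}

\begin{claim}\label{error}
We have $\|\mathcal H(0)\|_\cY\lesssim\tau^2$. If $\|v_0\|_\cX\le\tau^{3/2}$, then $D\mathcal H(v_0)$ differs from $J$ on $\{r\ge\sigma\}$, and from $L_j$ on $\{r\le4\sigma\}$, by operators from $\cX$ to $\cY$ of norm $\tO(\tau^{1/2})$.
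\end{claim}

\begin{proof}
On a core, dilate by $1/\tau_j$. The metric becomes $O(\tau)$-close to the Euclidean one, $S$ becomes a fixed piece of $\mathcal C_1$, and $v_0$ becomes $O(\tau^{1/2})$ in $C^{2,\alpha}$. This proves the claim there.

Elsewhere we use \eqref{meancurv} with $f=f_0+v_0^\pm$, so that $\|f\|_\cX\lesssim\tau$. The properties of $\theta$ give $\|\mathcal Q(f)\|_\cY\lesssim\tau^2$ and $\|D\mathcal Q(f)\|\lesssim\tau$. On $\{r\ge\sigma\}$ we have $|\nabla f|\lesssim\sigma$, so $\mathcal N$ obeys the same bounds there. Since $Jf_0=0$ for $r\ge2\sigma$, this settles the outer region.

On $\{r\le4\sigma\}$ we have $\tau\theta\ge c$. Dropping $V$ and using the Euclidean metric changes the operator by $O(r^2|\nabla^2f|+r|\nabla f|+|f|)=\tO(\tau^2\theta)$. It changes the derivative by an operator of norm $\tO(\tau)$. We are left with the Euclidean minimal surface operator at $\gamma_{\tau_j}+\tilde h+v_0^\pm$, where $\tilde h=f_0-\gamma_{\tau_j}$. We have
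\[
|\nabla^k\tilde h|\lesssim\tau r^{1-k},\qquad|\nabla\gamma_{\tau_j}|+r|\nabla^2\gamma_{\tau_j}|\le C(\tau/r)^{d-1}.
\]
Since $|\nabla(\tilde h+v_0)|+r|\nabla^2(\tilde h+v_0)|\lesssim\tau^{1/2}$, the assertion about $L_j$ follows.

For $v_0=0$, the value of the operator is $\Delta_E\tilde h+\tO((\tau/r)^{2d-1})$, and the last term is $\tO(\tau^2\theta)$. Moreover $\Delta_Eh_j=(\Delta_E-J)\phi=\tO(\tau)$. The first cutoff in \eqref{f0} contributes $\tO(1)$ where $r\approx\tau$. The term with $e_{\tau_j}$ contributes $O(\sigma^2)$ where $r\approx\sigma$. Each of these is $\tO(\tau^2\theta)$.
\end{proof}

\begin{claim}\label{inverse}
Let $L=D\mathcal H(0)$. For each $f\in\cY$ there are unique $v\in\cX_0$ and $\mathbf m$ with $Lv+\mathbf m\cdot\hat\zeta=f$. They satisfy $\|v\|_\cX+\|\mathbf m\cdot\hat\zeta\|_\cY\lesssim\|f\|_\cY$.
\end{claim}

\begin{proof}
The problem is Fredholm of index zero. So it suffices to construct a linear approximate right inverse of norm $\tO(1)$ with error $\tO(\tau^{1/2})$. The construction uses an exponent $\delta$, which can be taken arbitrarily small. Assume $\|f\|_\cY=1$.

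\emph{The necks.} The matrix $\int\chi_0(|y|/\tau_0)\,y\otimes\nabla\gamma_{\tau_j}\,dy$ is a positive multiple of the identity. Thus $\hat\zeta_j$ and the constraint both pair non-degenerately with the horizontal translations. By Lemma \ref{catlemma} and scaling, we can solve
\[
L_jv_j+\mathbf m_j\cdot\hat\zeta_j=\chi(2r/\sigma)f
\]
on $\mathcal C_{\tau_j}$, and add a translation so that $v_j$ satisfies the constraint. For $r\le4\sigma$ and $k\le2$ we have $|\nabla^kv_j|\lesssim r^{2-k}\theta$. Also $|\mathbf m_j\cdot\hat\zeta_j|\lesssim\theta$. Put $v'=\sum\chi(r/\sigma)v_j$. By Claim \ref{error},
\[
Lv'+\mathbf m\cdot\hat\zeta=f-f'+\tO(\tau^{1/2}\theta),
\]
where $f'$ is supported in $\{r\ge\sigma/2\}$ and $\|f'\|_\cY\lesssim1$.

\emph{The sheets.} Treat the even and odd parts of $f'$ separately, and solve $J\Psi=f'$ on $\Gamma$. The mass of $|f'|$ within distance $\ell$ of any point is $\tO(1/N)$. By \eqref{sums}, the part of $f'$ at distance at least $\ell$ from a point contributes $\tO(1)$ to $\Psi$, $\nabla\Psi$ and $\nabla^2\Psi$ at that point. By the Green representation and Schauder estimates, the remaining part contributes $\tO(r^{2-k}\theta)$ to $\nabla^k\Psi$, with $r$ replaced by $\max(r,\sigma)$. Hence $\|\Psi\|_\cX\lesssim1$, and $\dot h_j=\Psi-\Psi(x_j)$ satisfies
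\begin{equation}\label{hdot}
|\nabla^k\dot h_j|\lesssim(\sigma/\tau)r^{1-k}\qquad(k\le2,\ \tau_j\le r\le4\sigma).
\end{equation}

For the odd part, let $v''=\Psi$ on $\{r\ge2\sigma\}$. Near $x_j$, let $v''$ be $\Psi(x_j)$ times the Jacobi field of vertical translation, plus $(1-\chi(r/2\tau_0))\dot h_j$.

For the even part, apply Lemma \ref{sizes}(3) with $b_j=\Psi(x_j)$. On $\{r\ge2\sigma\}$, put
\[
v''=\dot\phi:=\Psi+\sum_kq'(\tau_k)\dot\tau_kG(\cdot,x_k).
\]
Near $x_j$ we have $\dot\phi=\dot\tau_j(a'(\tau_j)+q'(\tau_j)\Phi)+\dot h_j$, with a new $\dot h_j$ that again satisfies \eqref{hdot}. There we put
\[
v''=\dot\tau_j\partial_\tau\gamma_{\tau_j}+\big(1-\chi(r/2\tau_0)\big)\dot h_j-\big(1-\chi(r/\sigma)\big)\dot\tau_j\partial_\tau e_{\tau_j}.
\]
The first term extends over the core as the Jacobi field of dilation.

In both cases $v''$ is radial for $r\le2\tau_0$, so $v''\in\cX_0$. Also $\|v''\|_\cX\lesssim1$, and $Jv''=f'$ on $\{r\ge2\sigma\}$. On $\{r\le2\sigma\}$, the operator $L_j$ kills the Jacobi field, and $\Delta_E\dot h_j=f'+\tO(\tau\theta)$. By \eqref{hdot}, the cutoff at $r\approx\tau$ and the term $(L_j-\Delta_E)\dot h_j$ are $\tO(\sigma\theta)$. The term with $\partial_\tau e_{\tau_j}$ is $\tO(\tau\theta)$. By Claim \ref{error}, $\|Lv''-f'\|_\cY\lesssim\tau^{1/2}$. So $(v'+v'',\mathbf m)$ is the required approximate solution.
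\end{proof}

By the two claims and the contraction principle, \eqref{proj} has a unique solution with $\|v\|_\cX\le\tau^{3/2}$. It satisfies
\begin{equation}\label{vsmall}
\|v\|_\cX\lesssim\tau^2,
\end{equation}
and the linearized problem at $v$ is invertible. Set $\Sigma_\x=S_v$, and let $\Omega_\x$ be the region between its sheets. This proves (2).

The equations in (2) depend smoothly on $\x$, and $S$ depends continuously on $\x$. The implicit function theorem and uniqueness therefore show that $\Sigma_\x$ is smooth in $\x$.

By \eqref{vsmall}, $\Sigma_\x$ is embedded. Its height is $\tO(\tau)$, its slope on $\{r\ge\sigma\}$ is $\tO(\sigma)$, and the rest has area $\tO(N\sigma^d)=o(1)$. This proves (1).

\subsection{Area and forces}
Let $f=f_0+v^\pm$ be the height of either sheet. From \eqref{f0} and \eqref{vsmall}, we have $\|f-\phi\|_\cX\lesssim\tau^2$ on $\{r\ge\sigma\}$, and
\begin{equation}\label{close}
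|\nabla(f-\gamma_{\tau_j})|\lesssim\tau,\qquad|\nabla f|\lesssim(\tau/r)^{d-1}\qquad(2\tau_j\le r\le2\sigma).
\end{equation}

\begin{claim}
Property (4) holds.
\end{claim}

\begin{proof}
Consider the area of one half of the neck over $B_\sigma(x_j)$, minus $|B_\sigma(x_j)|$. By \eqref{areael} and \eqref{close}, this differs from the same quantity for the Euclidean catenoid by $\tO(\tau^d\sigma)$. Indeed, the integrands differ by $\tO(\tau(\tau/r)^{d-1})$, and the core contributes $\tO(\tau^{d+1})$. The divergence theorem, applied to the position vector, gives the area of the half catenoid over $\{r\le\sigma\}$ as
\[
\frac1d\Big(\omega\sigma^d\sqrt{1-(\tau_j/\sigma)^{2d-2}}+q_j\gamma_{\tau_j}(\sigma)\Big).
\]

On $\{r\ge\sigma\}$ we have $\int(1+r\theta)^2\lesssim1$ and $|\nabla f|^2\lesssim\tau$. So, up to $\tO(\tau^3)=\tO(N\tau^{d+1})$, the area of the sheet exceeds that of its projection by
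\[
\frac12\int_{r\ge\sigma}|\nabla\phi|^2-V\phi^2=-\frac12\sum_j\int_{\partial B_\sigma(x_j)}\phi\,\partial_r\phi.
\]
On $\partial B_\sigma(x_j)$ we have $\phi=\gamma_{\tau_j}(\sigma)+\tO(\tau\sigma)$ and $|\partial_r\phi|\lesssim\sigma$. The flux of $\phi$ through this sphere is $q_j+\tO(\tau\sigma^d)$. Hence the $j$-th integral is $q_j\gamma_{\tau_j}(\sigma)+\tO(\tau^d\sigma)$.

Up to $\tO(\tau^d\sigma)$, each neck therefore changes the area of each sheet by
\[
-\frac{\omega}{2d}\tau_j^{2d-2}\sigma^{2-d}-\frac{d-2}{2d}q_j\gamma_{\tau_j}(\sigma).
\]
By \eqref{cat} this equals $-\frac12c_d\tau_j^d$, with the same error, where $c_2=\pi$ and $c_d=\frac{d-2}d\omega a(1)$ for $d\ge3$. Sum over $j$, and use \eqref{match} and \eqref{scales}.
\end{proof}

\begin{claim}
Properties (3) and (5) hold.
\end{claim}

\begin{proof}
Move $x_i$ along a geodesic with unit velocity $e$, and transport its normal coordinates in parallel. A point with fixed coordinates moves with velocity $\hat X=e+O(r^2)$, where $\nabla\hat X=O(r)$. By \eqref{vsmall},
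\[
\int_{\Omega_\x}\partial_e\zeta_i=\int\chi_0\,y\,\hat X(2f_0+v^++v^-)\,dy=\int\chi_0\,y\,\big(2\partial_e\gamma_{\tau_i}+o(1)\big)\,dy,
\]
where $\chi_0=\chi_0(|y|/\tau_0)$. This gives (3).

Let $X=\chi(r/\sigma)\hat X$, extended independently of $t$. Deforming $\Sigma_\x$ along $X$ while moving $x_i$ preserves all the constraints. So the normal speed of this deformation differs from that of the family $\Sigma_\x$ by a function orthogonal to $\zeta$. As $H=\mathbf m\cdot\zeta$, we obtain
\[
\partial_eF=\int_{\Sigma_\x}\dv_{\Sigma_\x}X.
\]

For $r\le\sigma$, we have $\dv_\Gamma X=O(\sigma)$ and
\[
\dv_{\Sigma_\x}X=\dv_\Gamma X+O\big(t^2+(r+|t|)|\nu^h|^2\big),
\]
where $\nu^h$ is the horizontal part of the normal. By \eqref{close}, this region contributes $2\int_{B_\sigma}\dv_\Gamma X+\tO(\tau^d\sigma)$.

On the annulus $\sigma\le r\le2\sigma$ we have $|\nabla f|\lesssim\sigma$ and $|\nabla X|\le C/\sigma$. Each sheet contributes the integral of
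\[
\Theta(x,f)\dv_\Gamma X+\tfrac12|\nabla f|^2\dv_\Gamma X-\langle\nabla_{\nabla f}X,\nabla f\rangle+\tO(\tau\sigma).
\]
On the annulus, $\Theta(x,f)$ is within $\tO(\tau\sigma^2)$ of a constant $1+\tO(\tau^2)$. So the first term integrates to $-\int_{B_\sigma}\dv_\Gamma X+\tO(\tau^d\sigma)$, which cancels the inner contribution.

Let $b=Nq\nabla P_i(x_i)$. By \eqref{green}, \eqref{sums} and \eqref{vsmall}, on the annulus
\[
\nabla f=q_i\nabla\Phi+b+\tO(\tau\sigma),
\]
with an additional term $O(q)$ when $d=2$. These errors, and the deviation of the metric and of $\hat X$ from their Euclidean values, change the integral by $\tO(\tau^d\sigma)$, plus $O(q^2)$ when $d=2$. Both are $o(Nq^2\ell)$.

Finally, for the harmonic function $f=q_i\Phi+b\cdot y$ and $X=\chi(r/\sigma)e$, the two quadratic terms integrate to
\[
\int_{r=\sigma}\partial_rf\,\partial_ef-\tfrac12|\nabla f|^2\,\frac{y\cdot e}{r}=q_i\,b\cdot e.
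\]
Adding the two sheets gives (5).
\end{proof}

This completes the proof of Proposition \ref{glue}.

\section{Proof of Theorem \ref{A}}\label{sec:A}

A stable non-degenerate hypersurface is strictly stable, so the ``only if'' part is the theorem of \cite{GMN}. It is also a special case of Theorem \ref{C}(1). For the converse we cannot simply quote \cite{PR}, because $\Sigma_N$ may be degenerate. Instead we reproduce the whole family $\Sigma_\x$ for the Allen-Cahn energy.

\subsection{Approximate solutions}
Let $\Sigma$ be a closed two-sided hypersurface, and let $(x,t)$ now denote Fermi coordinates over $\Sigma$. Let $H_t$, $\nabla_t$ and $\Delta_t$ refer to the parallel hypersurfaces. Suppose that $H=h$ on $\Sigma$ for a smooth ambient function $h$, and write
\[
H_t-h=tK_1+t^2K_2+O(t^3).
\]
Then $\mathcal J=-\Delta_0+K_1$ is the linearization of $H-h$. Define
\[
\mathcal P_h(u)=\e^2\Delta u-W'(u)-\e h\frac{1-u^2}{\sqrt2}.
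\]
For $U=U(x,z)$ with $z=(t-\xi(x))/\e$, we have
\begin{equation}\label{lap}
\e^2\Delta U=(1+|\nabla_t\xi|^2)U_{zz}+\e(H_t-\Delta_t\xi)U_z-2\e\langle\nabla_t\xi,\nabla_tU_z\rangle+\e^2\Delta_tU.
\end{equation}

Let $L_0=\partial_z^2-W''(\psi)$. If $\int f\psi'=0$ and $f$ is bounded by a polynomial times $\psi'$, then variation of constants gives a solution of $L_0\varphi=f$ with a bound of the same kind. Let $\psi_1$ be the odd solution of $L_0\psi_1=-z\psi'$. Put
\[
U_\xi=\psi(z)+\e^2K_1\psi_1(z),
\]
cut off to $\pm1$ at a fixed distance from $\Sigma$. Such cutoffs produce exponentially small errors, which we omit.

Now take $\Sigma=\Sigma_\x$ and $h=\mathbf m\cdot\zeta$, with $N$ fixed and $\x$ in a compact neighborhood of $\mathcal K$. Let $Z_\e$ be $\psi'(t/\e)$ times a fixed cutoff in $t$, and let $L_\e=\e^2\Delta-W''(U_0)$. Call $v$ \emph{orthogonal} if $\int v(x,t)Z_\e(t)\,dt=0$ for all $x\in\Sigma$.

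\begin{lemma}\label{linear}
For $\e$ small and $f\in C^{0,\alpha}_\e(M)$, there are a unique orthogonal $v$ and a unique function $k$ on $\Sigma$ with $L_\e v+kZ_\e=f$. They satisfy $\|v\|_{C^{2,\alpha}_\e}+\|k\|_{C^{0,\alpha}_\e}\le C\|f\|_{C^{0,\alpha}_\e}$.
\end{lemma}

\begin{proof}
We use three facts from \cite[Section 3]{Pacard}; see also \cite[Section 6]{GMN}.
\begin{itemize}
\item On $M$, the operator $\e^2\Delta-2$ has a uniformly bounded inverse from $C^{0,\alpha}_\e$ to $C^{2,\alpha}_\e$.
\item The same holds for $\e^2\Delta-W''(\psi(t/\e))$ on $\Sigma\times\R$, restricted to functions orthogonal to $\psi'(t/\e)$ on every vertical line.
\item Bounded solutions of $\Delta v=W''(\psi(x_n))v$ in $\R^n$ are multiples of $\psi'(x_n)$.
\end{itemize}

Integrate the equation against $Z_\e\,dt$. Orthogonality and $L_0\psi'=0$ give $\|k\|\le C\|f\|+C\e\|v\|$. If the estimate failed, we could rescale at a maximum of $|v|$ and use Schauder estimates. The limit would be a nonzero bounded entire solution of $\Delta v=2v$, or an orthogonal one of $\Delta v=W''(\psi)v$. Neither exists.

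For existence, solve $(\e^2\Delta-2)v_1=f$ and subtract from $v_1$ its projection onto $Z_\e$. The remaining right-hand side is $O(e^{-|t|/\e}\|f\|)$. Absorb its projection into $k$ and solve for the rest on $\Sigma\times\R$. By the maximum principle, this solution also decays exponentially in $|t|/\e$. After cutting it off and making it orthogonal, we are left with an error $O(\e\|f\|)$. A Neumann series finishes the proof.
\end{proof}

\subsection{The constrained problem}
Let $\Xi(u)=\int_u^1(1-s^2)\,ds/\sqrt2$. We look for $u=U_\xi+v$, with $v$ orthogonal, and for $\mathbf m'=\mathbf m+\dot{\mathbf m}$, such that
\begin{equation}\label{ACproj}
\mathcal F(\xi,\dot{\mathbf m},v):=\Big(\mathcal P_{\mathbf m'\cdot\zeta}(u),\ \frac{\e}{\sigma_0}\int_M\Xi(u)\zeta\Big)=0.
\end{equation}
This says that $u$ is critical for $E_\e$ under the constraint $\int\Xi(u)\zeta=0$, with multiplier $\mathbf m'$. On the unknowns we use the norm $\e\|\xi\|_{C^{2,\alpha}}+\e|\dot{\mathbf m}|+\|v\|_{C^{2,\alpha}_\e}$. On the target we use the norm of $C^{0,\alpha}_\e\times\R^{dN}$.

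By \eqref{lap}, and since $t=\xi+\e z$,
\begin{equation}\label{expand}
\mathcal P_{\mathbf m'\cdot\zeta}(U_\xi)=\e\psi'(z)\big(\mathcal J\xi-\dot{\mathbf m}\cdot\zeta|_\Sigma\big)+(U_\xi)_{zz}|\nabla_t\xi|^2+\e t\psi'(z)\mathcal R_1+\e^3\mathcal R_2.
\end{equation}
Here $\mathcal R_1$ is linear in $(t,\nabla\xi,\nabla^2\xi,\dot{\mathbf m})$ with smooth coefficients. The term $\mathcal R_2$ is smooth in these variables and in $(x,z)$, and it decays exponentially in $z$ with all its derivatives. Moreover $\int\Xi(U_0)\zeta=O(\e^2)$, because $\int_{\Omega_\x}\zeta=0$ and $\Xi(\psi(z))-\sigma_01_{\{z<0\}}$ is odd. Thus $\|\mathcal F(0)\|=O(\e^3)$.

On the ball of radius $\e^{5/2}$ we have $\|\xi\|_{C^{2,\alpha}}+|\dot{\mathbf m}|\le\e^{3/2}$ and $|z-t/\e|\le\e^{1/2}$. A variation of unit norm changes $\xi$ by at most $\e^{-1}$ and $z$ by at most $\e^{-2}$. The terms coupling $v$ to $U_\xi$ are $O(|v|)$. Differentiating \eqref{expand} and the constraint term by term, we find that on this ball $D\mathcal F$ is within $O(\e^{1/2})$ of
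\[
(\xi,\dot{\mathbf m},v)\longmapsto\Big(\e Z_\e\big(\mathcal J\xi-\dot{\mathbf m}\cdot\zeta|_\Sigma\big)+L_\e v,\ \e\int_\Sigma\xi\zeta\Big).
\]
By Lemma \ref{linear} and Proposition \ref{glue}(2), this operator has an inverse of norm $O(\e^{-\alpha})$. The loss comes from $\|k\|_{C^{0,\alpha}}\le\e^{-\alpha}\|k\|_{C^{0,\alpha}_\e}$.

As $\alpha=1/4$, the contraction principle gives a unique solution of \eqref{ACproj} in the ball, and its norm is $O(\e^{3-\alpha})$. Call it $u_\x$. Locally in $\x$, identify the Fermi coordinates of the $\Sigma_\x$ by a smooth family of diffeomorphisms of $M$. The implicit function theorem then shows that $u_\x$ is $C^1$ in $\x$.

\begin{proof}[\textbf{Proof of Theorem \ref{A}}]
Fix $N$ large. As $\e\to0$, the energy measure of $u_\x$ converges to $\sigma_0$ times the area measure of $\Sigma_\x$, and its nodal set converges to $\Sigma_\x$. Both limits are uniform on $\mathcal K$. By Proposition \ref{interior}, for all small $\e$ the function $\x\mapsto E_\e(u_\x)$ attains its maximum over $\mathcal K$ at an interior point. At that point, differentiating the constraint gives
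\[
0=\partial_{x_i}E_\e(u_\x)=-\mathbf m_i'\cdot\int_M\Xi(u_\x)\,\partial_{x_i}\zeta_i.
\]
The matrix on the right converges to $\sigma_0\int_{\Omega_\x}\partial_{x_i}\zeta_i$, which is invertible. Hence $\mathbf m'=0$ and $u_\x$ solves \eqref{AC}. The maximum principle gives $|u_\x|\le1$.

Finally, let $N=N(\e)$ tend to infinity slowly enough as $\e\to0$. By Proposition \ref{glue}(1), the resulting solutions have $\Gamma$ as their limit interface with multiplicity two.
\end{proof}

\begin{proof}[\textbf{Proof of Corollaries \ref{onesided} and \ref{bumpy}}]
The construction above applies to one-sided $\Gamma$ with non-degenerate unstable double cover. If the cover is strictly stable, then $\Gamma$ is not a limit interface, by \cite{GMN}. This proves Corollary \ref{onesided}.

For Corollary \ref{bumpy}, the double cover of an unstable one-sided $\Gamma$ is unstable, so the case $k=1$ is done. Each $\Sigma_N$ is two-sided and, by bumpiness, non-degenerate. It is unstable for large $N$ because the catenoid is unstable. By induction, $\Sigma_N$ is a limit interface of solutions on $M$ with multiplicity $2^{k-1}$. A diagonal sequence gives multiplicity $2^k$ on $\Gamma$.
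\end{proof}

\section{Proof of Theorem \ref{C}}\label{sec:deg}

Let $\Gamma$ be two-sided and stable. The operator $(\xi,b)\mapsto(-J\xi-b,\int\xi)$ is invertible. Indeed, for an element of its kernel, $Q(\xi)=0$, so $\xi$ is a multiple of the positive first eigenfunction and has mean zero.

The implicit function theorem gives graphs $\Gamma_s$ over $\Gamma$, whose heights have integral $s$, with constant mean curvature $H(s)$. Their normal speed $\varphi$ satisfies $\mathcal J\varphi=H'(s)$. At $s=0$ it is positive, by the maximum principle in the strictly stable case and because it is a first eigenfunction otherwise. So the $\Gamma_s$ foliate a neighborhood of $\Gamma$, and $\frac d{ds}|\Gamma_s|=H(s)\int\varphi$.

\subsection{Barriers}
Use the notation of Section \ref{sec:A} with $\Sigma=\Gamma_s$ and $h=H(s)$, where $|s|\le s_0$ and $s_0$ is small. We seek
\[
v_s=\psi(z)+\e^2K_1\psi_1(z)+\e^3\psi_2(x,z),\qquad z=\frac{t-\e^2\xi}{\e},\qquad c_\e(s)=H(s)+\e^2b(s),
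\]
with $v_s$ cut off to $\pm1$ as before. By \eqref{lap},
\[
\mathcal P_{c_\e(s)}(v_s)=\e^3\Big[L_0\psi_2+(\mathcal J\xi-b+K_2z^2)\psi'+H(s)K_1(\psi_1'+\sqrt2\psi\psi_1)\Big]+O(\e^4).
\]
We can choose $\psi_2$ to cancel the bracket provided that
\begin{equation}\label{b}
\mathcal J\xi-b+\beta_1K_2+\beta_2H(s)K_1=0,
\end{equation}
where $\beta_1=\sigma_0^{-1}\int z^2\psi'^2>0$ and $\beta_2$ is another universal constant. With the normalization $\int\xi=0$, this determines $\xi$ and $b$ as smooth functions of $s$.

Then $\mathcal P_{c_\e(s)}(v_s)=O(\e^4)$ and $|v_s|\le1+o(\e^4)$. Since $W''(v)+3(1-v^2)=2$, for a large constant $C_0$ and $C_1=3\sqrt2C_0$ we obtain
\begin{equation}\label{barrier}
\mathcal P_{c_\e(s)-C_1\e^3}(v_s-C_0\e^4)\ge C_0\e^4,\qquad
\mathcal P_{c_\e(s)+C_1\e^3}(v_s+C_0\e^4)\le-C_0\e^4.
\end{equation}

\begin{proof}[\textbf{Proof of Theorem \ref{C}(1)}]
The hypothesis implies $H'(s)\ge cs^2$ for small $|s|$. Hence $H(s')-H(s)\ge c(s'-s)^3$ for $s<s'$.

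Let $u=u_\e$ have nodal sets converging to $\Gamma$, and work in the region $\{|s|\le2s_0\}$. At distance $D$ from the nodal set, $1-|u|\le Ce^{-cD/\e}$ (see \cite[Section 8]{GMN}).

Choose the sign of $u$ so that it is positive above $\Gamma$. Then $u>v_{s_0}-C_0\e^4$. On the boundary of the region, $u>v_s-C_0\e^4$ for all $|s|\le s_0$. Decrease $s$ until the two functions first touch, at $s=s_+$. They must touch, because $u$ has zeros near $\Gamma$. At the contact point, \eqref{barrier} and $|u|\le1$ give $c_\e(s_+)<C_1\e^3$. The nodal set lies in $\{s\le s_++C\e\}$.

Next choose the sign of $u$ so that it is negative below $\Gamma$, and slide $v_s+C_0\e^4$ upwards from $s=-s_0$. We obtain $s_-$ such that $c_\e(s_-)>-C_1\e^3$ and the nodal set lies in $\{s\ge s_--C\e\}$. If $s_+>s_-$, then
\[
c(s_+-s_-)^3\le H(s_+)-H(s_-)\le C\e^2(s_+-s_-)+2C_1\e^3.
\]
In any case $s_+-s_-\le C\e$. So the nodal set lies within distance $C\e$ of the leaf $\Gamma_{s_+}$.

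We conclude as in \cite{GMN}. Rescalings of $u$ at points of this leaf converge to entire solutions $\tilde u$ with $|\tilde u|\to1$ uniformly as $|x_n|\to\infty$. If the two limits are opposite, then $\tilde u=\pm\psi(x_n-a)$ by Gibbons' conjecture, proved in \cite{Farina}.

If both limits are $1$, the barrier gives $\tilde u\ge\psi(x_n-a)$ for some $a$. Suppose there were a least such $a$. By the maximum principle in the range where $W''>0$, the difference would have infimum zero on some slab. A limit of horizontal translates of $\tilde u$ would then equal $\psi(x_n-a)$, which is impossible as $x_n\to-\infty$. So $\tilde u\equiv1$.

By exponential decay, the energy at distance more than $L\e$ from the leaf is $O(e^{-cL})$. Hence the limit energy is at most $\sigma_0|\Gamma|$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{C}(2)}]
Let $T=(\R/2\pi\mathbb Z)^d$. On $M=T\times S^1$, take a metric which near $s=0$ is
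\[
g=\varphi^2ds^2+e^{2\Lambda}dx^2,\qquad\varphi=e^{(1-s^2)\cos x_1},\qquad\Lambda=\frac1d\int_0^s\varsigma^5\varphi(x,\varsigma)\,d\varsigma.
\]
The slices $\Gamma_s$ have constant mean curvature $H(s)=s^5$ and normal speed $\varphi$. Thus $\Gamma=\Gamma_0$ is stable and $|\Gamma_s|\ge|\Gamma|+cs^6$. This parameter differs from the earlier one by a smooth change of variable, which does not affect the barriers.

We compute $b$. If $\Lambda$ is replaced by $0$, the slices are totally geodesic and $\Ric(\nu,\nu)=-\Delta\varphi/\varphi$. The Riccati and Codazzi equations then give
\[
2K_2=-(\nabla_\nu\Ric)(\nu,\nu)=\varphi^{-1}\partial_s(\Delta\varphi/\varphi).
\]
Restoring $\Lambda=O(s^6)$ changes this by $O(s^3)$. Multiply \eqref{b} by $\varphi$ and integrate. Since $\int\varphi\mathcal J\xi=H'(s)\int\xi=0$, we get
\[
b(s)\int_T\varphi=\frac{\beta_1}2\frac d{ds}\int_T|\nabla\log\varphi|^2+O(s^3).
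\]
Hence $b(s)=-\beta s+O(s^2)$ for some $\beta>0$. The function $c_\e(s)=s^5+\e^2b(s)$ therefore has zeros $s_\pm=\pm(\beta\e^2)^{1/4}(1+o(1))$, near which its derivative is $(4\beta+o(1))\e^2$. For a large fixed $L$,
\[
c_\e(s_\pm+L\e)>C_1\e^3,\qquad c_\e(s_\pm-L\e)<-C_1\e^3.
\]

Define
\[
\underline u=v_{s_-+L\e}-v_{s_+-L\e}-1-C_0\e^4,\qquad
\overline u=v_{s_--L\e}-v_{s_++L\e}-1+C_0\e^4.
\]
These functions are constant away from $\Gamma$, so they extend to $M$, and $\underline u<\overline u$. The two layers are at distance of order $\e^{1/2}$, so their interaction is $o(\e^4)$. By \eqref{barrier}, $\underline u$ is a subsolution of \eqref{AC} and $\overline u$ is a supersolution. Hence there is a solution between them.

This solution changes sign across each of the leaves $\Gamma_{s_\pm}$, and its nodal set lies within $O(\e)$ of them. As in part (1), each of the two layers contributes $\sigma_0$ times the area measure of $\Gamma$ in the limit. So $\Gamma$ has multiplicity two.
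\end{proof}

\end{document}
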